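# Estimating the Law of a Random Distribution with Empirical Measures: Minimax Rates for Sparse Data

Claude

*Autonomous unpublished manuscript*

## Abstract

When $n$ random distributions are each observed through $N$ data points, the most complete target of inference is the law that generates them. We determine the minimax risk for estimating this law in the Wasserstein-over-Wasserstein distance, for distributions on $[0,1]^d$ and without any regularity assumption. For all $n,N\ge2$ and up to constants depending on $d$, the risk is
$$\frac1{\log n}+\frac{\log N}{\min\{N,(N\log n)^{1/2}\}}\quad (d=1),\qquad\qquad \min(N,\log n)^{-1/d}\quad(d\ge2).$$
The optimal estimator converts each unsmoothed empirical measure into signed weights, averages the weights across samples, and projects the result onto the set of probability laws. On the line, the first $N$ terms of an exchangeable sequence determine its de Finetti measure to accuracy $(\log N)/N$, and this order is exact. Previously available bounds placed the accuracy between $1/N$ and $N^{-1/2}$. We also obtain the sharp rate for approximating Lipschitz functions on the Wasserstein space by polynomials.

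## 1 Introduction

Many studies record a few observations on each of many units, such as cohorts, patients or auctions, where every unit has its own distribution. The analysis of such data has largely concentrated on means, notably Wasserstein barycenters (Bigot et al., 2018; Peng et al., 2026) and their conditional versions (Zhou and Müller, 2023). Questions about variability, clusters or atypical units concern the entire law of the random distribution. This law is the de Finetti measure of the observations on one unit, and it is the basic unknown in hierarchical models.

A natural loss for this problem is the Wasserstein distance between laws whose ground metric is itself a Wasserstein distance (Nguyen, 2016; see Nguyen and Wei, 2026, for related theory). Because the space of distributions is infinite-dimensional, rates are logarithmic in the number $n$ of units even when the distributions are fully observed (Lei, 2020; Catalano and Lavenant, 2024). The cost of having only $N$ observations per unit is much less understood. Replacing each distribution by an individual estimate adds the error of that estimate, which is of order $N^{-1/2}$ on the line however large $n$ is.

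For distributions on two points one can do better. Tian et al. (2017) obtained the rate $1/N$ for large $n$, and Vinayak et al. (2019) established the minimax rate $1/\min\{N,(N\log n)^{1/2}\}$ for $N$ up to a power of $n$. These are the closest earlier results. Larger finite alphabets were studied by Li et al. (2015) and Ahdritz et al. (2025), with bounds that deteriorate as the alphabet grows. Binning does not carry the gain over to continuous data. With $D$ bins, the multivariate Jackson theorem of Newman and Shapiro (1964) gives an error of order $D/N+1/D$, which is at best $N^{-1/2}$. To our knowledge it has remained open whether the accuracy of individual estimates can be beaten for general distributions, and what the minimax rate is.

The form of our estimator parallels that of Zhou and Müller (2023), developed for regression with distributional responses. They leave each empirical measure unsmoothed, average across units with weights that may be negative, and project onto the Wasserstein space. Accuracy then comes from the ensemble, and no single distribution has to be estimated well. We also average and project, but one level higher, for laws on the Wasserstein space. There are no covariates, and the signed weights are chosen to undo the effect of sampling.

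The contributions are as follows. First, we find how accurately samples of size $N$ identify the law. Second, we obtain the minimax rate in both sample sizes and in every dimension, with no logarithmic gap. Third, we show that signed weights improve on the plug-in estimator exactly when $d\le2$. Fourth, we prove a sharp Jackson theorem on the Wasserstein space.

Several tools are borrowed. Combining polynomial approximation with unbiased estimation and moment matching follows Cai and Low (2011), Tian et al. (2017) and Han et al. (2018). Accumulating errors along a binary tree is familiar from Dwork et al. (2010). The lower bound on the line uses block composition of dual witnesses (Shi and Zhu, 2009; Sherstov, 2013) and a multiscale test function in the spirit of Halász (1981).

Section 2 fixes notation and Section 3 defines the estimator. The rates are stated in Section 4, and Section 5 describes the computation. All proofs are given in the Appendices.

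## 2 Preliminaries

Let $\mathcal W$ be the set of probability measures on $\Omega=[0,1]^d$, equipped with the 1-Wasserstein distance
$$d_{\mathcal W}(\mu,\mu')=\sup\Big\{\int\phi\,d(\mu-\mu'):\ \phi\text{ is 1-Lipschitz}\Big\}.$$
This space is compact with diameter $\sqrt d$. For $d=1$, $d_{\mathcal W}$ is the $L^1$ distance between distribution functions.

Let $\mathcal L$ be the set of probability laws on $\mathcal W$, and let $d_{\mathcal L}$ be the 1-Wasserstein distance on $\mathcal L$ with ground metric $d_{\mathcal W}$. For a finite signed measure $\sigma$ on $\mathcal W$, write $|\sigma|$ for its total variation norm and put
$$\|\sigma\|_*=\sup\Big\{\int f\,d\sigma:\ f\text{ is 1-Lipschitz on }\mathcal W,\ |f|\le\sqrt d\Big\}.$$
Then $\|\sigma\|_*\le\sqrt d\,|\sigma|$ and $d_{\mathcal L}(\Pi,\Pi')=\|\Pi-\Pi'\|_*$. The law of a sample of size $N$ under $\Pi\in\mathcal L$ is $\Pi^{(N)}=\int\mu^{\otimes N}\,d\Pi(\mu)$.

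Halving $\Omega$ repeatedly, cycling through the coordinates, produces a binary tree of cells. A cell $v$ of level $l$ has diameter at most $C2^{-l/d}$, a left child $v0$ and a right child $v1$. For $K\ge2$ define
$$\varepsilon_K=\frac{\log K}{K}\quad(d=1),\qquad\qquad\varepsilon_K=K^{-1/d}\quad(d\ge2).$$
Throughout, $c$ and $C$ are positive constants that depend only on $d$, as do the constants implicit in $\lesssim$ and $\asymp$.

## 3 Law Estimation with Empirical Measures

Suppose that $Y_{i1},\dots,Y_{iN}$ are sampled from $\nu_i$, and let $\hat\nu_i=N^{-1}\sum_j\delta_{Y_{ij}}$. The plug-in estimator of the law of $\nu_i$ is $n^{-1}\sum_i\delta_{\hat\nu_i}$. We replace each point mass $\delta_{\hat\nu_i}$ by a signed measure whose expectation is closer to $\delta_{\nu_i}$.

Fix an integer $K$ with $2\le K\le N$. Let $D=2^J$ be the largest power of two not exceeding $\varepsilon_K^{-d}$, and call the $D$ cells of level $J$ terminal. Let $\mathcal G$ consist of the probability measures on the centers of the terminal cells whose masses are multiples of $1/D$. As verified in Appendix A,
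$$\#\mathcal G\le4^D,\qquad\sup_{\mu\in\mathcal W}\min_{y\in\mathcal G}d_{\mathcal W}(\mu,y)\le CD^{-1/d}\le C\varepsilon_K.\tag{1}$$

**Proposition 1.** *There are homogeneous polynomials $P_y$, $y\in\mathcal G$, of degree $K$ in the probabilities of the terminal cells such that, for every $\mu\in\mathcal W$,*
$$\sum_{y}|P_y(\mu)|\le2,\qquad\Big\|\sum_yP_y(\mu)\delta_y-\delta_\mu\Big\|_*\le C\varepsilon_K.$$

The construction is explicit and treats the share of the left child in each cell of the tree. From $r$ observations, a sample proportion locates this share to within $r^{-1/2}$, whereas a polynomial of degree $r$ resolves it to within $1/r$. For $d\ge2$ the finest levels dominate the error, so each level can be given its own observations. On the line all levels matter equally, and this would be wasteful. There we use one empirical measure as the center of a Taylor expansion at every level, and spend only about $K/\log K$ further observations per level on the correction.

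Let $w_y(\hat\nu_i)$ be the U-statistic of the $i$th sample that is unbiased for $P_y(\nu_i)$. The proposed estimator is
$$\hat\Pi=\mathop{\arg\min}_{\Pi'\in\mathcal L,\ \Pi'(\mathcal G)=1}\|\Pi'-\tilde\Pi\|_*,\qquad\text{where}\quad\tilde\Pi=\frac1n\sum_{i=1}^n\sum_{y\in\mathcal G}w_y(\hat\nu_i)\,\delta_y.\tag{2}$$
The projection is needed because the weights can be negative.

## 4 Asymptotic Properties

We assume only the sampling model.

- **(C1)** The measures $\nu_1,\dots,\nu_n$ are independent with an arbitrary common law $\Pi\in\mathcal L$.
- **(C2)** Given $\nu_1,\dots,\nu_n$, the observations $Y_{ij}$, $1\le j\le N$, are independent, and $Y_{ij}$ has distribution $\nu_i$.

The first result describes what can be learned from infinitely many samples of size $N$.

**Theorem 1.** *For every $N\ge2$,*
$$\sup\big\{d_{\mathcal L}(\Pi,\Pi'):\ \Pi^{(N)}=\Pi'^{(N)}\big\}\ \asymp\ \sup_f\,\inf_h\,\sup_{\mu\in\mathcal W}\Big|f(\mu)-\int h\,d\mu^{\otimes N}\Big|\ \asymp\ \varepsilon_N,$$
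*where $f$ ranges over the 1-Lipschitz functions on $\mathcal W$ and $h$ over the bounded measurable functions on $\Omega^N$.*

The first quantity measures how far $N$ terms of an exchangeable sequence determine its de Finetti measure. The second is the error of best polynomial approximation on $\mathcal W$. On the line, accuracy $\varepsilon$ therefore requires of order $\varepsilon^{-1}\log(1/\varepsilon)$ observations per distribution, whereas estimating one distribution requires $\varepsilon^{-2}$.

For finite $n$, with $c_0=1/500$, we use (2) with
$$K=\big\lfloor\min\{N,\ c_0(N\log n)^{1/2},\ c_0\log n\,\log\log n\}\big\rfloor\quad(d=1),\qquad K=\big\lfloor\min\{N,\ c_0\log n\}\big\rfloor\quad(d\ge2).$$
If this gives $K<2$, we let $\hat\Pi$ be any fixed law.

**Theorem 2.** *Under (C1) and (C2), for all $n,N\ge2$,*
$$\inf_{\check\Pi}\sup_{\Pi\in\mathcal L}E\,d_{\mathcal L}(\check\Pi,\Pi)\ \asymp\ \begin{cases}\dfrac1{\log n}+\dfrac{\log N}{\min\{N,(N\log n)^{1/2}\}},&d=1,\\[3mm]\min(N,\log n)^{-1/d},&d\ge2,\end{cases}$$
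*where the infimum is over all estimators. The estimator $\hat\Pi$ attains these rates.*

The term $(\log n)^{-1/d}$ is the minimax rate for fully observed distributions. It is attained from samples if and only if $N\gtrsim\log n\,(\log\log n)^2$ when $d=1$, and if and only if $N\gtrsim\log n$ when $d\ge2$. For unequal sample sizes, the upper bound applies to any $n$ units with at least $N$ observations each.

To compare with the plug-in estimator, let $\Pi$ be the point mass at the uniform distribution. The plug-in risk is then $E\,d_{\mathcal W}(\hat\nu_1,\nu_1)$. This is of order $N^{-1/2}$ for $d=1$, and of order $\{(\log N)/N\}^{1/2}$ for $d=2$ (Ajtai et al., 1984), so the plug-in estimator is suboptimal in both cases.

For $d\ge3$ it is optimal. Indeed, $E\,d_{\mathcal W}(\hat\nu_1,\nu_1)\lesssim N^{-1/d}$ uniformly (Fournier and Guillin, 2015). Rounding to $\mathcal G$ shows that $n^{-1}\sum_i\delta_{\nu_i}$ has risk at most $CD^{-1/d}+C(4^D/n)^{1/2}$, and one can take $D$ to be a small multiple of $\log n$.

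## 5 Implementation

Write $P_y(\mu)=\sum_\alpha c_{y\alpha}p^\alpha$, where $p$ is the vector of terminal cell probabilities. The coefficients depend only on $K$ and $d$. Let $(a)_j=a(a-1)\cdots(a-j+1)$.

**Algorithm 1.**

1. For each $i$, count the observations $N_{i1},\dots,N_{iD}$ in the terminal cells.
2. Compute $w_y(\hat\nu_i)=\sum_\alpha c_{y\alpha}\prod_j(N_{ij})_{\alpha_j}/(N)_K$ for $y\in\mathcal G$.
3. Average the weights over $i$ to obtain $\tilde\Pi$.
4. Solve the projection problem in (2), which is a linear program.

No tuning depends on $\Pi$. The constants were chosen for convenience in the proofs, and we make no claim about performance at moderate sample sizes.

## Appendix A. Proofs of (1) and Proposition 1

### A.1 Reductions

Moving the mass of each terminal cell to its center costs at most $CD^{-1/d}$. We may therefore assume that $\mu$ is supported on the centers.

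There are $\binom{2D-1}{D}\le4^D$ elements in $\mathcal G$. Order the terminal cells as in the tree and round the cumulative masses of $\mu$ down to multiples of $1/D$. This gives $y\in\mathcal G$ with $|y(v)-\mu(v)|\le1/D$ for every cell $v$. For $d=1$, the two distribution functions differ by at most $1/D$. For $d\ge2$, telescoping a Lipschitz function along the centers of nested cells gives
$$d_{\mathcal W}(\mu,y)\le C\sum_{l\le J}2^{-l/d}\,2^l/D\le CD^{-1/d}.$$
This proves (1).

Call a *rule* any map from $K$ observations to finite signed measures on $\mathcal G$. The expectation of a rule under $\mu^{\otimes K}$ has the form $\sum_yP_y(\mu)\delta_y$, with $P_y$ homogeneous of degree $K$. It suffices to find a rule whose expectation is within $1/K$, in total variation norm, of a probability law under which $E\,d_{\mathcal W}(y,\mu)\le C\varepsilon_K$. For bounded $K$ a constant rule works, so we assume that $K$ is large.

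Write $p_v=\mu(v)$ and $\theta_v=p_{v0}/p_v$, with $\theta_v=1/2$ if $p_v=0$. We use the following device twice.

*Unbiased substitution.* Suppose that each level has its own auxiliary sample, and that $r_v$ observations of the sample for the level of $v$ fall in $v$. Given all the $r_v$, the indicators that these observations fall in $v0$ are Bernoulli$(\theta_v)$ and independent within and across cells. Let $\Lambda_v(\theta_v)$ be a polynomial of degree at most $r_v$ whose coefficients are finite signed measures on $\mathbb R$. The coefficients may depend on the counts $r_u$ and on data independent of the auxiliary samples. Replace $\theta_v^j$ by the product of the first $j$ indicators in $v$, and take the product measure over $v$. The result is computable from the data and has conditional expectation $\bigotimes_v\Lambda_v(\theta_v)$.

### A.2 The case $d\ge2$

For each $r\ge0$, the Jackson kernel is an even probability density on $[-\pi,\pi]$ that is a trigonometric polynomial of degree at most $r$ and has first absolute moment at most $C/(r+1)$ (DeVore and Lorentz, 1993, Chapter 7). Let $Z$ have this density. For $\theta=(1+\cos\beta)/2$, let $\Lambda^{(r)}(\theta)$ be the law of $t=\{1+\cos(\beta+Z)\}/2$. This law is an even trigonometric polynomial in $\beta$, and hence a polynomial of degree at most $r$ in $\theta$. Moreover $E|t-\theta|\le C/(r+1)$.

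Give level $l<J$ an auxiliary sample of size $K_l=\lfloor K2^{-(J-l)/4}/6\rfloor$. These sizes sum to at most $K$. Apply unbiased substitution with $\Lambda_v=\Lambda^{(r_v)}$. Map $t=(t_v)$ to the measure $\mu_t$ whose left-child shares are $t_v$, and then to a nearest element of $\mathcal G$. The expectation of this rule is a probability law.

Couple $\mu_t$ and $\mu$ by descending the tree together until the first disagreement. This gives
$$d_{\mathcal W}(\mu_t,\mu)\le\sum_v\operatorname{diam}(v)\,p_v\,|t_v-\theta_v|.$$
Since $r_v$ is binomial, $p_vE(r_v+1)^{-1}\le(K_l+1)^{-1}$. As $1-1/d\ge1/2$ and $2^J\le K$,
$$E\,d_{\mathcal W}(\mu_t,\mu)\le\frac CK\sum_{l<J}2^{l(1-1/d)}\,2^{(J-l)/4}\le CK^{-1/d}.$$
Together with (1), this proves the proposition for $d\ge2$.

### A.3 The case $d=1$

Let $\upsilon$ be uniform on the $D$ centers, and put $\bar\mu=(\mu+\upsilon)/2$. A homogeneous polynomial in the cell probabilities of $\bar\mu$ can be written as one of the same degree in those of $\mu$. We may thus construct the rule from observations of $\bar\mu$. In this subsection $p_v$ and $\theta_v$ refer to $\bar\mu$, so that $p_v\ge2^{-l-1}$ at level $l$.

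Put $\lambda=\log K$, and let $L$ be the largest integer with $2^L\le K/(200\lambda^2)$. Then $L\le\min(J,2\lambda)$. Split the observations into a main sample and a second sample, each of size $\lfloor K/3\rfloor$, and auxiliary samples of size $\lfloor K/(6\lambda)\rfloor$ for the levels $l<L$.

For a cell $v$ of level $l<L$, let $m_v$ be its count in the main sample, and let $\hat\theta_v=m_{v0}/m_v$. Call $v$ active if $m_v\ge1$ and $r_v\ge3\lambda$.

*Step 1: an ideal law and its polynomial approximation.* Let $\kappa$ be the probability density proportional to $\{\sin(z/4)/z\}^4$. It has mean zero and finite variance, and it is entire of exponential type one. Bernstein's inequality in $L^1$ states that an integrable entire function $g$ of exponential type one satisfies $\|g'\|_1\le\|g\|_1$ (Boas, 1954, Chapter 11). Hence $\|\kappa^{(j)}\|_1\le1$ for all $j$.

For an active cell put $\omega_v=(m_vr_v)^{1/2}/3$, and let $\Gamma_v$ be the law with density $t\mapsto\omega_v\kappa\{\omega_v(t-\theta_v)\}$. Let $\Lambda_v$ be its Taylor polynomial of degree $r_v-1$ in $\theta_v$ around $\hat\theta_v$. For an inactive cell put $\Gamma_v=\Lambda_v=\delta_{1/2}$. In the active case, Taylor's formula and the inequality $a^r/r!\le e^a$ give
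$$e_v:=|\Lambda_v-\Gamma_v|\le\frac{(\omega_v|\hat\theta_v-\theta_v|)^{r_v}}{r_v!}\le\exp\big(-2r_v+e^2\omega_v|\hat\theta_v-\theta_v|\big).$$

Reveal all the $r_v$, and then reveal the counts $m_{v0}$ in breadth-first order of $v$. Given the past, $m_{v0}$ is binomial with parameters $m_v$ and $\theta_v$. By Hoeffding's lemma,
$$E(e_v\mid\text{past})\le2\exp\Big(-2r_v+\frac{e^4\omega_v^2}{8m_v}\Big)\le2e^{-r_v}\le2K^{-3}.$$
For inactive cells $e_v=0$. There are fewer than $K$ cells, so successive conditioning yields
$$E\Big|\bigotimes_v\Lambda_v-\bigotimes_v\Gamma_v\Big|\le E\prod_v(1+e_v)-1\le(1+2K^{-3})^K-1\le1/K.\tag{3}$$

*Step 2: the rule.* Given $t=(t_v)$, define signed masses down to level $L$ by
$$\hat p_\Omega=1,\qquad\hat p_{v0}=\hat p_vt_v,\qquad\hat p_{v1}=\hat p_v(1-t_v).$$
Let $\hat\nu$ be the empirical measure of the second sample, and let $a_v$ be the rightmost terminal center in $v$. Set
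$$\tilde\mu=\hat\nu+\sum_{v\text{ of level }L}\{\hat p_v-\hat\nu(v)\}\delta_{a_v}.$$
Let $y\in\mathcal G$ be nearest to $2\tilde\mu-\upsilon$ in the $L^1$ distance between distribution functions. By (1),
$$d_{\mathcal W}(y,\mu)\le C\varepsilon_K+4\int_0^1|F_{\tilde\mu}-F_{\bar\mu}|.\tag{4}$$
The rule applies unbiased substitution to the $\Lambda_v$ and pushes the result forward under $t\mapsto y$. By (3), it remains to bound $E\,d_{\mathcal W}(y,\mu)$ when, given the counts, $t$ has the probability law $\bigotimes_v\Gamma_v$.

*Step 3: accuracy of the ideal law.* At levels $l<L$ we have $Kp_v\ge200\lambda^2$. The means of $m_v$ and $r_v$ are at least $Kp_v/4$ and $Kp_v/(7\lambda)\ge28\lambda$, respectively. By Chernoff's bound, with probability at least $1-1/K$ all these counts are at least half their means. The complementary event contributes at most $1/K$ to $E\,d_{\mathcal W}(y,\mu)$.

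Condition on counts in the good event. All cells are then active, and the $t_v-\theta_v$ are independent and centered, with variances
$$\sigma_v^2\le C/\omega_v^2\le C\lambda/(Kp_v)^2.$$
For an ancestor $u$ of $v$, let $u'$ be its child on the path to $v$. Since $p_{u'}\ge100\lambda^2/K$,
$$E\hat p_v^2=p_v^2\prod_u\big(1+\sigma_u^2p_u^2/p_{u'}^2\big)\le p_v^2\,(1+C\lambda^{-3})^L\le Cp_v^2.$$

Let $\phi$ be the indicator of an initial segment of cells of level $L$, and let $\phi_v$ be its conditional mean on $v$ under $\bar\mu$. Telescoping $\sum_v\hat p_v\phi_v$ over the levels gives
$$\int\phi\,d(\tilde\mu-\bar\mu)=\sum_{v\text{ of level}<L}\hat p_v(t_v-\theta_v)(\phi_{v0}-\phi_{v1}).$$
The terms are orthogonal, and at most one per level is nonzero. Each has second moment at most $C\lambda/K^2$. The sum therefore has expected absolute value at most $C(L\lambda)^{1/2}/K\le C\lambda/K$.

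Now let $z$ lie in a cell $v$ of level $L$. If $z\ge a_v$, then $F_{\tilde\mu}(z)-F_{\bar\mu}(z)$ is a sum of the form just treated. If $z<a_v$, it is such a sum plus $(\hat\nu-\bar\mu)(v\cap[0,z])$, which is centered with variance at most $4p_v/K$. By the Cauchy–Schwarz inequality,
$$E\int_0^1|F_{\tilde\mu}-F_{\bar\mu}|\le\frac{C\lambda}K+\sum_{v\text{ of level }L}2^{-L}\Big(\frac{4p_v}K\Big)^{1/2}\le\frac{C\lambda}K+2\Big(\frac{2^{-L}}K\Big)^{1/2}\le\frac{C\lambda}K.$$
With (4), this completes the proof of Proposition 1. ∎

## Appendix B. Upper Bounds in Theorems 1 and 2

For Theorem 1, take $K=N$ and subtract a constant from $f$ so that $|f|\le\sqrt d$. By Proposition 1, the polynomial $\sum_yf(y)P_y$ is uniformly within $C\varepsilon_N$ of $f$. If $\Pi^{(N)}=\Pi'^{(N)}$, every function $\int h\,d\mu^{\otimes N}$ has the same integral under both laws. The first quantity in Theorem 1 is therefore at most twice the second, and both are $O(\varepsilon_N)$.

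Theorem 2 requires a bound on the size of the weights.

**Lemma 1.** *Let $P$ be a homogeneous polynomial of degree $K\le N$ in $D$ variables with $|P|\le2$ on the probability simplex. Let $U$ be its U-statistic, computed from $N$ independent draws from $p$. Then $EU^2\le2^{D+2}\exp(240K^2/N)$.*

*Proof.* Let $h_j$ be the $j$th Hoeffding projection of the symmetric kernel of $P$, and put $T_j=\binom Kjh_j$. This is a symmetric tensor on the space $H$ of centered functions in $L^2(p)$, whose dimension $D'$ is less than $D$. The Hoeffding decomposition gives
$$EU^2=\sum_{j=0}^K\binom Nj^{-1}\|T_j\|^2,\qquad P\{p(1+g)\}=\sum_{j=0}^K\langle T_j,g^{\otimes j}\rangle\quad(g\in H).$$
The second identity extends to complex $g$.

The polynomial $Q(x)=P(x_1^2,\dots,x_D^2)$ is homogeneous of degree $2K$ and bounded by 2 on the real unit sphere. On a real Hilbert space, a homogeneous polynomial and its symmetric multilinear form have the same norm (Banach, 1938). Expanding $Q(a+ib)$ for real vectors $a,b$ therefore gives
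$$|Q(a+ib)|\le2(\|a\|+\|b\|)^{2K}.$$
The principal square root satisfies $|\sqrt{1+z}-1|\le|z|$. So if $g$ is complex with $\|g\|\le R$, then $p(1+g)=x^2$ coordinatewise for some $x$ with $\|x-\sqrt p\|\le R$. It follows that $|P\{p(1+g)\}|\le2(1+2R)^{2K}\le2e^{4KR}$.

Cauchy's estimate with $R=j/(4K)$ now shows that $|\langle T_j,g^{\otimes j}\rangle|\le2(4eK/j)^j$ for complex unit vectors $g$ and $j\ge1$. For a standard complex Gaussian vector $\zeta$ in the complexification of $H$,
$$E|\langle T_j,\zeta^{\otimes j}\rangle|^2=j!\,\|T_j\|^2,\qquad E\|\zeta\|^{2j}=j!\binom{D'+j-1}{j}\le j!\,2^{D+j}.$$
Thus $\|T_j\|^2\le2^{D+j+2}(4eK/j)^{2j}$. Using $\binom Nj\ge(N/j)^j$ and $j^j\ge j!$, we obtain
$$EU^2\le2^{D+2}\sum_{j\ge0}\frac{(32e^2K^2/N)^j}{j!},$$
and $32e^2<240$. ∎

We may assume that $n$ exceeds a constant, since otherwise the rate in Theorem 2 is bounded below. Then $K\ge2$. Integrating Proposition 1 over $\Pi$ gives $\|E\tilde\Pi-\Pi\|_*\le C\varepsilon_K$. By independence across samples, (1) and Lemma 1,
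$$E\|\tilde\Pi-E\tilde\Pi\|_*\le\sqrt d\sum_{y\in\mathcal G}\Big\{\frac{E\,w_y(\hat\nu_1)^2}n\Big\}^{1/2}\le C\,2^{5D/2}\,e^{120K^2/N}\,n^{-1/2}.$$
For $d\ge2$, both $D$ and $K^2/N$ are at most $c_0\log n$. For $d=1$ and large $n$, we have $D\le K/\log K\le2c_0\log n$ and $K^2/N\le c_0^2\log n$. In either case the last display is at most $Cn^{-1/4}$.

By (1), some law supported on $\mathcal G$ is within $C\varepsilon_K$ of $\Pi$. The definition of the projection then gives $d_{\mathcal L}(\hat\Pi,\Pi)\le2\|\tilde\Pi-\Pi\|_*+C\varepsilon_K$. Hence
$$E\,d_{\mathcal L}(\hat\Pi,\Pi)\lesssim\varepsilon_K+n^{-1/4}.$$
Substituting the chosen $K$ yields the rates in Theorem 2. ∎

## Appendix C. Lower Bounds in Theorems 1 and 2

We use two standard facts (Tsybakov, 2009, Chapter 2).

- *Le Cam's bound.* If $d_{\mathcal L}(\Pi_0,\Pi_1)\ge\delta$ and the corresponding laws of the data have total variation distance at most $1/2$, then the minimax risk is at least $\delta/4$.
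- *The Varshamov–Gilbert bound.* For $m\ge8$, the cube $\{0,1\}^m$ contains at least $2^{m/8}$ points with pairwise Hamming distances at least $m/8$.

**Lemma 2.** *For every $m\ge1$ there are laws $\pi_m^0,\pi_m^1$ on $\{0,1\}^m$ whose marginals agree on every set of at most $m/100$ coordinates, and whose supports are at Hamming distance at least $m/8$.*

*Proof.* For $m<100$, take point masses at opposite corners. Otherwise, the number of multilinear monomials of degree at most $m/100$ is at most $2^{0.081m}<2^{m/8}$. Some nonzero signed measure on a Varshamov–Gilbert set therefore annihilates all of them. Normalize its positive and negative parts. ∎

### C.1 The terms $N^{-1/d}$ and $(\log n)^{-1/d}$

Partition $\Omega$ into $m=q^d$ cubes of side $1/q$. In cube $j$, let $z_{j,0}$ and $z_{j,1}$ be the center shifted by $\pm1/(4q)$ in the first coordinate. All these points are at least $1/(2q)$ apart. Put $\mu_s=m^{-1}\sum_j\delta_{z_{j,s_j}}$ for $s\in\{0,1\}^m$. If $s$ and $s'$ differ in at least $m/8$ coordinates, then
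$$d_{\mathcal W}(\mu_s,\mu_{s'})\ge\delta:=1/(16q).$$

First let $q$ be minimal with $m\ge100N$. The probability of any $N$-tuple under $\mu_s$ depends on at most $N$ coordinates of $s$. The images of $\pi_m^0$ and $\pi_m^1$ under $s\mapsto\mu_s$ thus induce the same law of a sample. Their distance is at least $\delta\asymp N^{-1/d}$. This proves the lower bound in Theorem 1 for $d\ge2$, and gives the term $N^{-1/d}$ in Theorem 2.

Next let $q$ be minimal with $2^{m/8}\ge4n$. Draw $s_1,\dots,s_{2n}$ independently and uniformly from a Varshamov–Gilbert set, and let $\Pi=(2n)^{-1}\sum_a\delta_{\mu_{s_a}}$. Reveal to the estimator the indices and values of the $n$ sampled measures. Redraw the unrevealed $s_a$, of which there are at least $n$, to obtain $\Pi'$.

Given the revealed information, $\Pi$ and $\Pi'$ have the same distribution. Each redrawn atom is at distance at least $\delta$ from the support of $\Pi$ with probability at least $1/2$. Hence $E\,d_{\mathcal L}(\Pi,\Pi')\ge\delta/4$. By the triangle inequality, every estimator has Bayes risk at least $\delta/8\asymp(\log n)^{-1/d}$, even if the $\nu_i$ are observed. This completes the proof of Theorem 2 for $d\ge2$.

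### C.2 A multiscale construction on the line

For a function $\xi$ on $[0,1]$ with $\int\xi=0$ and $\int\xi^2=\rho^2<1$, put $x=(1-\rho^2)^{1/2}+\xi$. Then $x^2$ is a probability density, and we denote its distribution by $\mu_\xi$.

**Lemma 3.** *For $k\ge1$ and $0<\rho\le1/100$, there are two finitely supported laws on step functions $\xi$ with $\int\xi=0$ and $\int\xi^2=\rho^2$ that have the following properties.*

*(a) Every polynomial of degree at most $k$ in the values of $\xi$ has the same expectation under both laws.*

*(b) If $\xi$ lies in the first support and $\xi'$ in the second, then $d_{\mathcal W}(\mu_\xi,\mu_{\xi'})\ge c\rho\log(2k)/k$.*

*Proof.* Let $L$ be the least positive integer with $10^{-4}L8^L\ge k$. Then $8^{-L}\ge c\log(2k)/k$. The letter $I$ ranges over the 8-adic intervals of levels $l=0,\dots,L-1$. Such an interval has length $|I|=8^{-l}$ and eight children.

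*Construction.* Consider the step functions on $[0,1]$ whose values on successive eighths are
$$\psi=(1,1,-1,-1,-1,-1,1,1),\qquad\tilde\psi=(1,-1,1,-1,-1,1,-1,1).$$
They are symmetric about $1/2$, and $1,\psi,\tilde\psi,\psi\tilde\psi$ are orthonormal. For a unit vector $u\in\mathbb R^2$, let $\chi_{I,u}$ be the copy of $u_1\psi+u_2\tilde\psi$ on $I$, with the same values, and zero elsewhere. With $\eta=\rho/\sqrt L$ and $e(\alpha)=(\cos\alpha,\sin\alpha)$, put
$$\xi=\eta\sum_I\chi_{I,e(\alpha_I)}.$$
The summands are centered and orthogonal, so $\int\xi=0$ and $\int\xi^2=\rho^2$.

For $b\in\{0,1\}$, the angles are generated in three steps.

1. Draw $(b_0,\dots,b_{L-1})$ from $\pi_L^b$.
2. Independently for each level $l$, draw the $8^l$ bits $s_I$ of that level from $\pi_{8^l}^{b_l}$.
3. With $M_I=8^L|I|$, set $\alpha_I=\pi(2j_I+s_I)/M_I$, where the $j_I$ are independent and uniform on $\{0,\dots,M_I-1\}$.

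*Proof of (a).* A polynomial of degree at most $k$ is a linear combination of characters $\exp(i\sum_Ia_I\alpha_I)$ with integers $a_I$ satisfying $\sum_I|a_I|\le k$. Averaging over the $j_I$ gives zero unless $M_I$ divides $a_I$ for every $I$. In the remaining case, the average depends only on the bits indexed by $S=\{I:a_I\ne0\}$, and
$$\sum_{I\in S}|I|\le k8^{-L}\le10^{-4}L.$$
Call a level heavy if $S$ contains more than a fraction $1/100$ of its intervals. There are at most $L/100$ heavy levels. By Lemma 2, the conditional expectation given $(b_0,\dots,b_{L-1})$ depends only on the $b_l$ of heavy levels. By Lemma 2 again, the unconditional expectation does not depend on $b$.

*Proof of (b).* Fix $\xi$ and $\xi'$, with bits $s$ and $s'$. Their vectors $(b_l)$ differ on at least $L/8$ levels. On each such level, at least one eighth of the bits differ. Therefore
$$\sum_{I:\,s_I\ne s_I'}|I|\ge L/64.\tag{5}$$

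Let $x_I$ be the mean of $x$ on $I$. On an interval of level $l$, the mean of $x^2$ is $x_I^2+(L-l)\eta^2$. The martingale expansion of $x^2$ is thus $x^2=1+\sum_I\Delta_I$, where
$$\Delta_I=2\eta x_I\chi_{I,e(\alpha_I)}+\eta^2\big(\chi_{I,e(\alpha_I)}^2-1_I\big).$$
The last term is a multiple of the copy of $\psi\tilde\psi$ on $I$. Each $\Delta_I$ is centered and symmetric on $I$, so it is orthogonal to affine functions.

Let $g_{I,u}$ be continuous, zero outside $I$ and affine on each child, with the same means on the children as $|I|\chi_{I,u}$. To obtain it, start from zero at the left endpoint, determine the next four knot values successively, and reflect about the midpoint of $I$. Its derivative is constant on each child, integrates to zero, and is bounded by an absolute constant $C_0$.

The function $g_{I,u}$ integrates to zero, so it is orthogonal to constants and to $\Delta_{I'}$ for $I'\supsetneq I$. It is affine on every $I'\subsetneq I$, so it is orthogonal to these $\Delta_{I'}$ as well. Consequently,
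$$\int g_{I,u}\,x^2=2\eta|I|^2x_I\,\langle u,e(\alpha_I)\rangle.$$
Choose $u$ separately for each $I$, and write $g_I=g_{I,u}$, so that
$$\int g_I\,(x^2-x'^2)=2\eta|I|^2\,\big\|x_Ie(\alpha_I)-x_I'e(\alpha_I')\big\|\ge0.\tag{6}$$
If $s_I\ne s_I'$, then $\alpha_I-\alpha_I'$ is an odd multiple of $\pi/M_I$, and hence $\|e(\alpha_I)-e(\alpha_I')\|\ge2/M_I$. If in addition $x_I,x_I'\ge1/2$, the norm in (6) is at least $(x_Ix_I')^{1/2}\cdot2/M_I\ge1/M_I$. In that case (6) is at least $2\eta8^{-L}|I|$.

Under Lebesgue measure, the partial sums of $\sum_Ig_I'$ over the levels form a martingale with increments bounded by $C_0$. Stop it when its absolute value first exceeds $16C_0\sqrt L$. Let $\phi$ be the sum of the $g_I$ whose derivatives enter the stopped martingale. The Lipschitz constant of $\phi$ is at most $17C_0\sqrt L$.

Let $B$ be the set of points at which stopping occurs, or at which the mean of $\xi$ or $\xi'$ over some containing interval exceeds $1/4$ in absolute value. Kolmogorov's maximal inequality gives
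$$|B|\le1/256+32\rho^2\le1/128.$$
Every $I\not\subset B$ enters $\phi$ and has $x_I,x_I'\ge1/2$. The intervals contained in $B$ have total length at most $L/128$. By (5) and (6),
$$d_{\mathcal W}(\mu_\xi,\mu_{\xi'})\ge\frac{\int\phi\,(x^2-x'^2)}{17C_0\sqrt L}\ge\frac{2\eta\,8^{-L}\,L/128}{17C_0\sqrt L}=c\rho\,8^{-L}.$$
This proves (b). ∎

### C.3 Completion for $d=1$

Let $\Pi_0$ and $\Pi_1$ be the two laws of $\mu_\xi$ from Lemma 3. By (b), $d_{\mathcal L}(\Pi_0,\Pi_1)\ge c\rho\log(2k)/k$.

A sample from $\mu_\xi$ has density $(x^{\otimes N})^2$. Expand $x^{\otimes N}$ into its $2^N$ orthogonal terms, and let $V$ be the sum of those with at most $k/2$ factors $\xi$. Then $\|V\|_2\le1$ and
$$\|x^{\otimes N}-V\|_2^2=\tau:=\Pr\{\mathrm{Bin}(N,\rho^2)>k/2\}.$$
It follows that $\|(x^{\otimes N})^2-V^2\|_1\le2\sqrt\tau$. By (a), $V^2$ has the same pointwise expectation under both laws. The total variation distance between $\Pi_0^{(N)}$ and $\Pi_1^{(N)}$ is therefore at most $2\sqrt\tau$.

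First take $k=2N$ and $\rho=1/100$. Then $\tau=0$, so $\Pi_0^{(N)}=\Pi_1^{(N)}$, while $d_{\mathcal L}(\Pi_0,\Pi_1)\gtrsim(\log N)/N$. This completes the proof of Theorem 1 and gives the term $(\log N)/N$ in Theorem 2.

It remains to obtain the term $(\log N)/(N\log n)^{1/2}$. If $N\le\log n$, it is at most $(\log N)/N$. If $N\ge(28\log n)^3$, it is $O(1/\log n)$, which is covered by Section C.1.

In the remaining range, take $k=14\log n$ and $\rho^2=10^{-4}(\log n)/N$. Chernoff's bound gives
$$\tau\le\exp\{(e-1)N\rho^2-k/2\}\le n^{-6}.$$
The two laws of the full data then have total variation distance at most $2n\sqrt\tau\le1/2$. Since $\log(2k)\ge(\log N)/3$, Le Cam's bound shows that the minimax risk is at least $c(\log N)/(N\log n)^{1/2}$. This completes the proof of Theorem 2. ∎

## References

Ahdritz, G., Gollakota, A., Gopalan, P., Peale, C. and Wieder, U. (2025). Provable uncertainty decomposition via higher-order calibration. *ICLR*.

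Ajtai, M., Komlós, J. and Tusnády, G. (1984). On optimal matchings. *Combinatorica* 4, 259–264.

Banach, S. (1938). Über homogene Polynome in $(L^2)$. *Studia Math.* 7, 36–44.

Bigot, J., Gouet, R., Klein, T. and López, A. (2018). Upper and lower risk bounds for estimating the Wasserstein barycenter of random measures on the real line. *Electron. J. Stat.* 12, 2253–2289.

Boas, R. P. (1954). *Entire Functions*. Academic Press.

Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* 39, 1012–1041.

Catalano, M. and Lavenant, H. (2024). Hierarchical integral probability metrics: a distance on random probability measures with low sample complexity. *ICML*.

DeVore, R. A. and Lorentz, G. G. (1993). *Constructive Approximation*. Springer.

Dwork, C., Naor, M., Pitassi, T. and Rothblum, G. N. (2010). Differential privacy under continual observation. *STOC*.

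Fournier, N. and Guillin, A. (2015). On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* 162, 707–738.

Halász, G. (1981). On Roth's method in the theory of irregularities of point distributions. In *Recent Progress in Analytic Number Theory*, Vol. 2. Academic Press.

Han, Y., Jiao, J. and Weissman, T. (2018). Local moment matching: a unified methodology for symmetric functional estimation and distribution estimation under Wasserstein distance. *COLT*.

Lei, J. (2020). Convergence and concentration of empirical measures under Wasserstein distance in unbounded functional spaces. *Bernoulli* 26, 767–798.

Li, J., Rabani, Y., Schulman, L. J. and Swamy, C. (2015). Learning arbitrary statistical mixtures of discrete distributions. *STOC*.

Newman, D. J. and Shapiro, H. S. (1964). Jackson's theorem in higher dimensions. In *On Approximation Theory*. Birkhäuser.

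Nguyen, X. (2016). Borrowing strength in hierarchical Bayes: posterior concentration of the Dirichlet base measure. *Bernoulli* 22, 1535–1571.

Nguyen, X. and Wei, Y. (2026). Optimal transport based theory for latent structured models. arXiv:2601.11465.

Peng, J., Stijven, F., Wang, L. and Gilbert, P. B. (2026). Estimating the Wasserstein barycenter of one-dimensional distributions under sparse sampling. arXiv:2606.10096.

Sherstov, A. A. (2013). The intersection of two halfspaces has high threshold degree. *SIAM J. Comput.* 42, 2329–2374.

Shi, Y. and Zhu, Y. (2009). Quantum communication complexity of block-composed functions. *Quantum Inf. Comput.* 9, 444–460.

Tian, K., Kong, W. and Valiant, G. (2017). Learning populations of parameters. *NeurIPS*.

Tsybakov, A. B. (2009). *Introduction to Nonparametric Estimation*. Springer.

Vinayak, R. K., Kong, W., Valiant, G. and Kakade, S. M. (2019). Maximum likelihood estimation for learning populations of parameters. *ICML*.

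Zhou, Y. and Müller, H.-G. (2023). Wasserstein regression with empirical measures and density estimation for sparse data. arXiv:2308.12540.
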